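\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}{\mathfrak{p}}
\newcommand{\iq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sha}{Sha}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmAB}{Theorem AB}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corC}{Corollary C}

\title{The Malle exponent of solvable groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global function field and $G$ a solvable transitive group of order prime to the characteristic. We show that $K$ has $y^{a(G)+o(1)}$ extensions of group $G$ with discriminant of norm at most $y$, where $a(G)$ is the exponent predicted by Malle. The constant field is arbitrary. The main point is the lower bound. It comes from a Grunwald type theorem: cyclic local behaviour, ramified or not, can be prescribed at most places of a finite set, at the cost of a negligible amount of extra ramification. The proof combines a variant of Shafarevich's shrinking method with a determinant method applied to the derivatives of polynomial points.
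\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Malle conjecture}
Let $K$ be a global field and $G\subset S_d$ a non-trivial transitive group. Denote by $N(K,G,y)$ the number of extensions $E/K$ of degree $d$, inside a fixed separable closure, with Galois group $G\subset S_d$ and discriminant of norm $\le y$. For $g\in G$, let $\ind(g)$ be $d$ minus the number of orbits of $g$, and put $a(G)=1/\min_{g\ne1}\ind(g)$. Galois extensions correspond to the regular representation. For it, $a(G)=(|G|(1-1/l))^{-1}$, with $l$ the least prime factor of $|G|$.

\begin{conj}[\cite{Mal}; see \cite{EV} for function fields]\label{conj}
Assume that the characteristic of $K$ does not divide $|G|$. For every $\eps>0$ and all large $y$,
$$y^{a(G)}\ll N(K,G,y)\ll y^{a(G)+\eps}.$$
\end{conj}

Over number fields, D\`ebes \cite{Deb} and Motte \cite{Mot} obtain lower bounds $y^{\alpha}$ by specializing a regular extension of $K(T)$. Their exponent $\alpha$ is smaller than $a(G)$. The true exponent is known for special classes, such as nilpotent groups in the regular representation \cite{KM}. For a general solvable group, Shafarevich's theorem provides extensions but does not count them.

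From now on, $K$ is a global function field with constant field $\F_q$ of characteristic $p$. Conjecture \ref{conj} is known there for abelian groups \cite{Wri} and for $S_3,S_4,S_5$ \cite{DW,BSW}. For general $G$ and $K=\F_q(t)$, the upper bound is due to Ellenberg, Tran and Westerland \cite{ETW}, the exact order of magnitude to Landesman and Levy \cite{LL}, and the leading constant to Santens \cite{San}. These three works use the homology of Hurwitz spaces and require $q$ to be large in terms of $G$. We keep $K$ fixed and treat all solvable groups.

\begin{thmA}
Let $K$ be any global function field and $G\subset S_d$ a non-trivial solvable transitive group of order prime to $p$. For every $\eps>0$ and all large $y$,
$$y^{a(G)-\eps}\le N(K,G,y)\le y^{a(G)+\eps}.$$
The lower bound holds already for regular extensions, that is, those whose Galois closure has constant field $\F_q$.
\end{thmA}

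Our main contribution is the lower bound. The upper bound follows from corollary C below by a known d\'evissage, used by Alberts over number fields \cite{Alb}.

Theorem A determines the exponent, but it falls short of conjecture \ref{conj} in two respects. An $\eps$ remains in the lower bound. Also, number fields are not covered, because corollary C relies on differentiation in $\F_q[t]$.

\subsection{The Grunwald problem}
Write $\Gamma_K$ for the absolute Galois group of $K$ and $\Gamma_v$ for a decomposition group at a place $v$. For a finite set $S$ of places, $\deg S$ is the sum of their degrees. A \emph{Grunwald problem} is a family of continuous homomorphisms $(\rho_v:\Gamma_v\to G)_{v\in S}$. One looks for a surjection $\rho:\Gamma_K\to G$ whose restrictions are conjugate to the $\rho_v$. Over number fields, the unramified problem is treated for regular Galois groups in \cite{DG,Mot}. Demeio \cite{Demeio} has solved the problem for solvable groups, up to the Brauer--Manin obstruction.

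Solutions usually ramify at additional places. To reach the Malle exponent, one must make this extra ramification negligible compared with $\deg S$. We achieve this by giving up a small share of the local conditions. Call a Grunwald problem \emph{$m$-cyclic} if each $\rho_v$ has cyclic image, and $q^{\deg v}\equiv1 \pmod m$ whenever $\rho_v$ is ramified.

\begin{thmB}
Let $G$ be a solvable group of order prime to $p$, and let $0<\eps<1$. There are positive integers $m,n$, with $p\nmid m$, having the following property. Let $(\rho_v)_{v\in S}$ be an $m$-cyclic Grunwald problem with $\deg S\le D$, and let $S=S_1\sqcup\dots\sqcup S_n$ be any partition. Then there is a surjection $\rho:\Gamma_K\to G$, defining a regular extension, such that
\begin{enumerate}
\item for at least $(1-\eps)n$ indices $i$, $\rho|_{\Gamma_v}$ is conjugate to $\rho_v$ for all $v\in S_i$;
\item $\rho$ is unramified at each $v\in S$ at which $\rho_v$ is unramified;
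\item the places outside $S$ where $\rho$ ramifies have total degree $o(D)$.
\end{enumerate}
\end{thmB}

Here and in \S2 and \S4, the symbols $O$ and $o$ refer to $D\to\infty$. They are uniform in all data except $K$, the finite groups involved, $\eps$ and $n$. The word ``bounded'' means $O(1)$.

\subsection{Diophantine results}
The size of the auxiliary places is governed by torsion in the class groups of the intermediate fields. We control it by counting points on a hypersurface.

Let $F\in\F_q[t][X_1,\dots,X_s]$ have total degree $\le d$ in the $X_i$ and coefficients of degree $\le e$. Given integers $0\le e_i\le e$, put
$$\mathcal B=\{x\in\F_q[t]^s:\ \deg x_i\le e_i\},\qquad
T_x=\{v\in\mathcal B:\ \nabla F(x)\cdot v=0\}.$$

\begin{thmC}
Given $q,s,d$ and $\eps>0$, there are $\tau>0$ and $e_0$ such that, for $e\ge e_0$ and all $F,\mathcal B$ as above,
$$\#\{x\in\mathcal B:\ F(x)=0,\ \nabla F(x)\ne0,\ \dim_{\F_q}T_x\le\tau e\}\le q^{\eps e}.$$
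\end{thmC}

\begin{corC}
Fix $q$, an integer $n$, a prime $\ell\ne p$ and $\eps>0$. For all separable extensions $M/\F_q(t)$ of degree $\le n$ and genus $g$, we have $|\Pic^0(M)[\ell]|\ll q^{\eps g}$.
\end{corC}

This is the function field form of the $\ell$-torsion conjecture. We know no published proof, so we include one. It rests on the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}, which is also the diophantine tool of \cite{Mot}, with several primes at once as in Salberger's work \cite{Sal}. We apply it to a point together with its derivatives, weighted by their order. The resulting gain of a harmonic sum is an idea of Green--Griffiths and Demailly \cite{GG,Demailly}. Auxiliary polynomials in Hasse derivatives are also used in coding theory \cite{BCPZZ}.

In \S2 we state two intermediate results and derive theorems A and B from them. Theorem C and corollary C are proved in \S3, and the intermediate results in \S4. The logical order is
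$$\text{Th C}\Rightarrow\text{Cor C}\Rightarrow\text{Th \ref{cheb}}\Rightarrow\text{Th \ref{emb}}\Rightarrow\text{Th B}\Rightarrow\text{Th AB}\Rightarrow\text{Th A},$$
where the last step also uses theorem \ref{cheb} for the upper bound.

\section{Two intermediate results and their applications}

\subsection{Statements of theorems \ref{cheb} and \ref{emb}}
The first result supplies small auxiliary places.

\begin{theorem}[Chebotarev type]\label{cheb}
Let $\deg S=O(D)$, and let $M/K$ be a tame Galois extension of bounded degree, unramified outside $S$. Fix a prime $\ell\ne p$. Let $\Omega=\Omega(M,S)$ be the maximal elementary abelian $\ell$-extension of $M$ unramified outside $S$. Then $[\Omega:K]=q^{o(D)}$. Moreover, every element of $\Gal(\Omega/K)$ is the Frobenius of a place of $\Omega$ lying over some place $v\notin S$ of degree $o(D)$.
\end{theorem}

The second solves split embedding problems with local conditions. We regard $U$ as a subgroup of $P\rtimes U$.

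\begin{theorem}[Shafarevich type]\label{emb}
Let a finite group $U$ act on a finite $\ell$-group $P$, both of order prime to $p$. Let $0<\eps<1$, and fix $n$ large in terms of $P,U,\eps$. Suppose given
\begin{itemize}
\item a set of places $S=S_0\sqcup S_1\sqcup\dots\sqcup S_n$ with $\deg S=O(D)$;
\item a homomorphism $\varphi:\Gamma_K\to U$ unramified outside $S$;
\item for each $v\in S\setminus S_0$, a lift $\rho_v:\Gamma_v\to P\rtimes U$ of $\varphi|_{\Gamma_v}$.
\end{itemize}
Then there are a lift $\rho:\Gamma_K\to P\rtimes U$ of $\varphi$ and a set $I\subset\{1,\dots,n\}$ with $|I|\ge(1-\eps)n$ such that
\begin{enumerate}
\item $\rho|_{\Gamma_v}$ is $P$-conjugate to $\rho_v$ for $v\in\bigcup_{i\in I}S_i$, and to $\varphi|_{\Gamma_v}$ for the other $v\in S$;
\item the places outside $S$ where $\rho$ ramifies have total degree $o(D)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of theorem B assuming theorem \ref{emb}}
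We start with Ore's classical reduction \cite[IX.6]{NSW}. If $G\neq1$, its Fitting subgroup is not contained in its Frattini subgroup. So $G=PU$, with $P$ normal of prime power order and $U$ a proper subgroup. By induction, $G$ is a quotient of a group $G_k$, where
$$G_0=1,\qquad G_j=P_j\rtimes G_{j-1},$$
and each $P_j$ has prime power order prime to $p$. Put $m=|G_k|$. Take $n$ so large that theorem \ref{emb} applies to each pair $(P_j,G_{j-1})$ with $\eps/k$ in place of $\eps$.

For each $i$ and each $h\in G$, add to $S_i$ a new place $v$ of degree $O(\log D)$ with $q^{\deg v}\equiv1\pmod m$. Equip it with a totally ramified surjection $\rho_v:\Gamma_v\to\langle h\rangle$.

Every $\rho_v$ lifts to some $\tilde\rho_v:\Gamma_v\to G_k$. If $\rho_v$ is unramified, we take an unramified lift. Otherwise $\Gamma_v^{\rm ab}/m\simeq(\Z/m)^2$, so $\rho_v=h^{\chi}$ for some $h\in G$ and some $\chi:\Gamma_v\to\Z/m$, and we lift $h$.

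We now construct $\varphi_j:\Gamma_K\to G_j$ successively. Call a block $S_i$ \emph{intact} at stage $j$ if, for all $v\in S_i$, $\varphi_j|_{\Gamma_v}$ is conjugate to the image of $\tilde\rho_v$. After conjugating $\tilde\rho_v$, we may assume that the two are equal. Apply theorem \ref{emb} to $\varphi_j$, with $S_0$ the set of places outside the blocks where $\varphi_j$ ramifies. As local lifts, use the images of the $\tilde\rho_v$ in $G_{j+1}$ on intact blocks, and $\varphi_j|_{\Gamma_v}$ on the others. Each stage spoils at most $\eps n/k$ blocks and adds ramification of degree $o(D)$. The image $\rho$ of $\varphi_k$ in $G$ therefore satisfies (1), (2) and (3).

At least one block remains intact. So the subgroup of $G$ generated by the inertia groups of $\rho$ meets every conjugacy class. By Jordan's lemma it equals $G$. Hence $\rho$ is surjective and the extension is regular. \qed

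\subsection{A unified version of theorems A and B}
As in \cite{Deb,Mot}, the count is compatible with Frobenius conditions at small places.

\begin{thmAB}
Let $G\subset S_d$ be as in theorem A, let $\eps>0$, and let $y$ be large. Let $S_y$ be the set of places of norm $\le\log y$, and choose a conjugacy class $\mathcal F_v\subset G$ for each $v\in S_y$. Then at least $y^{a(G)-\eps}$ of the extensions counted by $N(K,G,y)$ are regular, unramified on $S_y$, and have Frobenius class $\mathcal F_v$ at a proportion $\ge1-\eps$ of the places $v\in S_y$.
\end{thmAB}

\begin{proof}
Fix a small $\eta>0$, and let $m,n$ be given by theorem B for $\eta$. Choose $g\in G$ with $\ind(g)=\iota:=1/a(G)$. Let $r$ be the largest integer with
$$q^r\equiv1\pmod m\qquad\text{and}\qquad q^{(\iota+2d\eta)nr}\le y.$$
Let $\mathcal P$ be the set of places of degree $r$, so that $|\mathcal P|\sim q^r/r$. We have $\deg S_y=O(r)$. Cut $S_y$ into $n$ parts whose sizes differ by at most one.

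Take distinct places $v_1,\dots,v_n\in\mathcal P$. Let $S_i$ consist of $v_i$ and the $i$-th part of $S_y$. Prescribe a totally ramified surjection onto $\langle g\rangle$ at $v_i$, and an unramified homomorphism with Frobenius in $\mathcal F_v$ at each $v\in S_y$. Theorem B gives a surjection $\rho$ which misses at most $2\eta|S_y|$ Frobenius conditions. The associated extension of degree $d$ is tame, so its discriminant has degree at most
$$\iota nr+d\eta nr+o(r)\le\log_qy.$$

For large $y$, the ramified places of degree $r$ all belong to $\{v_1,\dots,v_n\}$, and there are at least $(1-\eta)n$ of them. So a given extension arises from $O(|\mathcal P|^{\eta n})$ tuples. The number of distinct extensions obtained is therefore
$$\gg|\mathcal P|^{(1-\eta)n}=y^{(1-\eta)/(\iota+2d\eta)+o(1)}.$$
It remains to take $\eta$ small enough.
\end{proof}

\subsection{Proof of theorem A}
The lower bound is contained in theorem AB.

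For the upper bound, put $D=a(G)\log_qy$. An extension counted by $N(K,G,y)$ is unramified outside a set $S$ with $\deg S\le D$, and there are $O(q^D)$ such sets. It suffices to show that only $q^{o(D)}$ homomorphisms $\Gamma_K\to G$ are unramified outside a given $S$.

Let $A$ be a minimal normal subgroup of $G$; it is an elementary abelian $\ell$-group. By induction, the induced homomorphism to $G/A$ can be chosen in $q^{o(D)}$ ways. Fix it, and let $M$ be the field it cuts out. Its lifts factor through $\Gal(\Omega(M,S)/K)$. By theorem \ref{cheb} this group has order $q^{o(D)}$, so it is generated by $o(D)$ elements. Hence there are at most $|A|^{o(D)}$ lifts. \qed

\section{Proof of the diophantine theorem C and corollary C}

Put $R=\F_q[t]$ and $k=\F_q(t)$, and extend $\deg$ to $k$. The degree of a vector or a matrix is the largest degree of an entry. The letter $C$ denotes constants depending only on $s$ and $d$. We call \emph{solutions} the points counted in theorem C, for some $\tau\le1$ to be chosen.

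\subsection{Basic data}

\subsubsection{Coordinates attached to a solution}
The first lemma says that a vector $v\in\mathcal B$ is almost determined by $\nabla F(x)\cdot v$.

\begin{lemma}\label{frame}
Let $x$ be a solution and $J=\nabla F(x)$. There are $B\in{\rm GL}_s(R)$ and $\theta\in R^s$, with $B$, $B^{-1}$ and $\theta$ of degree $\le Ce$, such that
$$\deg\big(B^{-1}v-t^{-(d+1)e}(J\cdot v)\,\theta\big)\le\tau e\qquad\text{for all }v\in\mathcal B.$$
\end{lemma}

\begin{proof}
For $v\in k^s$, put $\|v\|=\max_i(\deg v_i-e_i)$. The set $\mathcal B$ is the space of sections of $\bigoplus\mathcal O(e_i)$ on $\mathbb P^1$. The subbundle with generic fibre $\ker J$ splits as $\bigoplus_{i=1}^{s-1}\mathcal O(a_i)$, and its space of sections is $T_x$. So $a_i\le\tau e$. The quotient line bundle embeds in $\mathcal O((d+1)e)$ through $J$, whence $a_i\ge-Ce$. The splitting gives an $R$-basis $b_1,\dots,b_{s-1}$ of $R^s\cap\ker J$, of degree $\le Ce$, with
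$$\Big\|\sum\lambda_ib_i\Big\|=\max_i(\deg\lambda_i-a_i)\qquad(\lambda_i\in k).$$
Choose $b_s\in R^s$ of degree $\le Ce$ such that $J\cdot b_s$ is the gcd of the entries of $J$. Let $B$ be the matrix with columns $b_1,\dots,b_s$.

Choose $i_0$ maximizing $\deg J_i+e_i$. Let $u$ be the $i_0$-th unit vector divided by $J_{i_0}$. Then $J\cdot u=1$ and $\|(J\cdot v)u\|\le\|v\|$ for all $v$. So for $v\in\mathcal B$, the vector $v'=v-(J\cdot v)u$ lies in $\ker J$ and satisfies $\|v'\|\le0$. Hence $\deg(B^{-1}v')\le\tau e$. As $\deg(J\cdot v)\le(d+1)e$, we can take for $\theta$ the polynomial part of $t^{(d+1)e}B^{-1}u$.
\end{proof}

Fix $C$ as in the lemma, so large that $x$ and all $B^{-1}v$ with $v\in\mathcal B$ also have degree $\le Ce$. Set
$$b=s^2+2s,\qquad\kappa=d+2,\qquad\eta=\eps/(4b+2).$$
Choose an integer $\lambda$ with
\begin{equation}\label{lambda}
\eta^2\lambda>16\kappa(bC+1),
\end{equation}
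and put $m=p^\lambda$, $\tau=1/(sm)$ and $N=b+s(m-1)$. Until the end of \S3.3, implied constants may depend on $q,s,d,\eps$, but not on $e$, $F$ or $\mathcal B$.

The Hasse derivatives $\partial^{(j)}$ are defined by $f(t+T)=\sum_j(\partial^{(j)}f)T^j$. They preserve $\mathcal B$. To each solution $x$ attach one point
$$\hat x=(y,\xi_1,\dots,\xi_{m-1})\in R^N,\qquad y=(x,B,\theta)\in R^b,\qquad\xi_j=B^{-1}\partial^{(j)}x\in R^s.$$
Let $\Sigma$ be the set of these points. We must show that $|\Sigma|\le q^{\eps e}$.

Give the coordinates of $y$ order $0$ and weight $1$. Give the coordinates of $\xi_j$ order $j$ and weight $w_j=\kappa(2j-1)$.

\begin{lemma}\label{triang}
There are $s$-tuples $P_j$ of polynomials over $k$ on $\mathbb A^N$, of weight $<w_j$, such that $\deg(\xi_j-P_j)\le\tau e$ at every point of $\Sigma$.
\end{lemma}

\begin{proof}
Apply $\partial^{(j)}$ to $F(x)=0$. This expresses $J\cdot\partial^{(j)}x$ as a polynomial, depending only on $F$, in the derivatives of $x$. Each of its monomials has at most $d$ factors, whose orders are $<j$ and have sum $\le j$. Substitute $\partial^{(i)}x=B\xi_i$ for $i\ge1$, multiply by $t^{-(d+1)e}\theta$, and call the result $P_j$. The degree estimate is lemma \ref{frame}.

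A monomial of $P_j$ has weight at most $d+1+\sum w_i$, where the sum runs over the factors of positive order $i$. This sum is $0$ if there is no such factor. It is at most $w_{j-1}$ if there is one, and at most $\kappa(2j-2)$ if there are several. In each case it is $\le w_j-\kappa$.
\end{proof}

Put $r=\lfloor\eta e/(mN)\rfloor$. In this section, a \emph{prime} is a monic irreducible polynomial of degree $r$. For a set $I$ of primes, an \emph{$I$-class} is a congruence class of $\Sigma$ modulo $\prod_{\pi\in I}\pi^m$. Since $\partial^{(j)}(\pi^{2m}R)\subset\pi^mR$ for $j<m$, the $I$-class of $\hat x$ depends only on $y$ modulo $\prod_{\pi\in I}\pi^{2m}$. Therefore
\begin{equation}\label{classes}
\text{if }|I|=2N,\text{ there are at most }q^{4b\eta e}\text{ $I$-classes.}
\end{equation}
It is essential that this bound does not grow with $m$.

\subsubsection{Thin varieties}
Let $Y\subset\mathbb A^N$ be an irreducible variety over $\bar k$. Let $\delta(Q)$ be the transcendence degree on $Y$ of the coordinates of order $<Q$. We call $Y$ \emph{thin} if $\delta(Q)\le\eta Q$ for some $Q\in\{1,p,\dots,p^\lambda\}$. Points are thin.

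\begin{lemma}\label{thin}
If $Y$ is thin and of bounded degree, then $|\Sigma\cap Y|\ll q^{\eta e}$. If $Y$ is not thin, then some coordinates $z_1,\dots,z_\delta$ form a transcendence basis of $\bar k(Y)$ whose weights $w(z_i)$ satisfy
$$\sigma:=\sum_i\frac1{w(z_i)}\ge\frac{\eta\lambda}{4\kappa}.$$
\end{lemma}

\begin{proof}
Suppose $\delta(Q)\le\eta Q$. Write $x=\sum_{i<Q}t^ix^{[i]}$ with $x^{[i]}\in\F_q[t^Q]^s$. For $j<Q$ the operator $\partial^{(j)}$ is $\F_q[t^Q]$-linear. So $(\partial^{(j)}x)_{j<Q}$ and $(x^{[i]})_{i<Q}$ differ by a fixed unitriangular matrix. Thus, for $\hat x\in Y$, the point $(x^{[i]})_i$ lies on a fixed variety $Z$ of bounded degree and of dimension $\le\eta Q$. Its coordinates lie in a set $\mathcal A$ with at most $q^{e/Q+1}$ elements. The Schwartz--Zippel bound $\deg Z\cdot|\mathcal A|^{\dim Z}$ gives the first claim.

If $Y$ is not thin, choose the $z_i$ greedily by increasing order. Exactly $\delta(Q)$ of them have order $<Q$. If $z_i$ has order $j_i$, then $w(z_i)\le2\kappa(j_i+1)$. Hence
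$$\eta\lambda\le\sum_{a=0}^{\lambda}\frac{\delta(p^a)}{p^a}\le\sum_i\frac2{j_i+1}\le4\kappa\sigma.\qedhere$$
\end{proof}

\subsection{A Heath-Brown type result}

\begin{prop}\label{det}
Let $e$ be large, and let $Y$ be irreducible, of bounded degree and not thin. There is a polynomial $\Delta_Y$ of bounded degree, not identically zero on $Y$, with the following properties.
\begin{enumerate}
\item Its values on $\Sigma\cap Y$ lie in $R$ and have degree $O(e)$.
\item Let $I$ be a set of at least $N$ primes, and fix an $I$-class. Let $\Sigma'$ be the set of points of $Y$ in this class at which $\Delta_Y$ is divisible by no $\pi\in I$. Then some polynomial of bounded degree vanishes on $\Sigma'$ but not on $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{First step: definition of $\Delta_Y$.} Suppose that some polynomial of degree $\le\deg Y$ vanishes on $\Sigma\cap Y$ but not on $Y$. We take it as $\Delta_Y$; then $\Sigma'$ is empty and we are done.

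Assume now that there is no such polynomial. Let $z=(z_i)$ be as in lemma \ref{thin}, and denote all the coordinates by $u_1,\dots,u_N$. Each $u_l$ satisfies on $Y$ an irreducible relation $G_l(z,u_l)=0$ of degree $\le\deg Y$. Up to a scalar, $G_l$ is the only relation of degree $\le\deg G_l$ between $z$ and $u_l$ that holds on $\Sigma\cap Y$. By Cramer's rule, we may take its coefficients in $R$ and of degree $O(e)$.

Write $G_l(z,U)=H_l(z,U^{Q_l})$, with $Q_l$ a power of $p$ and $\partial_UH_l\ne0$. Put
$$\Delta_Y=\prod_l(\partial_UH_l)(z,u_l^{Q_l}).$$
No factor vanishes identically on $Y$, by minimality of $G_l$. Property (1) is clear.

\emph{Second step: choice of monomials.} Let $h(W)$ be the dimension of the space of functions on $Y$ given by polynomials of weight $\le W$, with $h(W)=0$ for $W<0$. Put $\mathcal S(W)=\sum_{a\ge1}h(W-a)$. We have $\mathcal S(W+1)=\mathcal S(W)+h(W)$ and $1\le\mathcal S(W)\le W^{N+1}$ for $W\ge1$. Exponential growth is thus impossible over a long range, so some bounded $W\ge1$ satisfies $\mathcal S(W)\ge4\kappa m\,h(W)$. Fix it, and write $\mathcal S=\mathcal S(W)$ and $h=h(W)$. As the function $h(\cdot)$ is non-decreasing, every weight $w\le2\kappa m$ satisfies
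\begin{equation}\label{sum}
\sum_{a\ge1}h(W-aw)\ge\frac{\mathcal S-wh}{w}\ge\frac{\mathcal S}{2w}.
\end{equation}

Fix a monomial order refining the weight. Let $f_1,\dots,f_h$ be the standard monomials of weight $\le W$, that is, those which are not leading monomials of elements of the ideal of $Y$. They are linearly independent on $Y$. So it suffices to prove that
$$\mathcal D=\det\big(f_i(\hat x_j)\big)_{i,j}\in R$$
is zero for all $\hat x_1,\dots,\hat x_h\in\Sigma'$. Suppose that $\mathcal D\ne0$.

\emph{Third step: upper bound.} Replace every $\xi_j$ by $\xi_j-P_j$ in $f_i$. By lemma \ref{triang}, this changes $f_i$, on $Y$, by a combination of standard monomials of smaller weight. So $\mathcal D$ is unchanged.

A divisor of a standard monomial is standard. Hence at most $h(W-a)$ of the $f_i$ are divisible by $u_l^a$, and the exponents of $u_l$ in $f_1,\dots,f_h$ have sum $\le\mathcal S$. We obtain
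\begin{equation}\label{upper}
\deg\mathcal D\le(bCe+sm\tau e)\,\mathcal S=(bC+1)\,e\,\mathcal S.
\end{equation}

\emph{Fourth step: lower bound.} Let $c=z(\hat x_1)$, and let $R_I$ be the localization of $R$ at the primes of $I$. By Hensel's lemma there are unique series $\psi_l\in R_I[[Z_1,\dots,Z_\delta]]$ with
$$\psi_l(0)=u_l(\hat x_1)^{Q_l},\qquad H_l(c+Z,\psi_l)=0.$$
Put $Q_0=\max_lQ_l$ and $\phi_l=\psi_l^{Q_0/Q_l}$. By uniqueness of Hensel lifts, for all $\hat x\in\Sigma'$ and $\pi\in I$ we have, $\pi$-adically,
\begin{equation}\label{hensel}
u_l(\hat x)^{Q_0}=\phi_l(z(\hat x)-c).
\end{equation}

The variety defined by the equations $H_l(z,U_l)=0$ is \'etale over $z$-space at the image of $\hat x_1$. Near that point it coincides with the closure of the image of $Y$ under $(z,(u_l^{Q_l})_l)$, since this closure is irreducible of dimension $\delta$. So the $\phi_l$ satisfy exactly the same polynomial relations over $\bar k$ as the functions $u_l^{Q_0}$ on $Y$. These are the relations between the $u_l$, with coefficients raised to the power $Q_0$. Consequently, for each $W'$, the space $V_{W'}$ of polynomials of weight $\le W'$ in the $\phi_l$ has dimension $h(W')$. The series $f_i(\phi)$ form a basis of $V_W$.

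Let $\Lambda\subset\mathbb N^\delta$ be the set of lowest exponents, for the graded lexicographic order, of the non-zero elements of $V_W$. It has $h$ elements. The series attached to the coordinate $z_i$ is $c_i^{Q_0}+Z_i^{Q_0}$, so
$$Z_i^{aQ_0}\,V_{W-aw(z_i)}\subset V_W.$$
Hence at least $h(W-aw(z_i))$ elements $\alpha\in\Lambda$ have $\alpha_i\ge aQ_0$. Summing over $a$ and $i$, and using \eqref{sum}, we get $\sum_{\alpha\in\Lambda}|\alpha|\ge Q_0\sigma\mathcal S/2$.

By \eqref{hensel} and the Cauchy--Binet formula,
$$\mathcal D^{Q_0}=\sum_{A\subset\mathbb N^\delta,\ |A|=h}M_A\,\det\big((z(\hat x_j)-c)^\alpha\big)_{\alpha\in A,\ j},$$
where $M_A\in R_I$ is a minor of the coefficient matrix of the $f_i(\phi)$. For each $\nu$, the columns of degree $<\nu$ of this matrix have rank $\#\{\alpha\in\Lambda:|\alpha|<\nu\}$. So $M_A\ne0$ implies $\sum_{\alpha\in A}|\alpha|\ge\sum_{\alpha\in\Lambda}|\alpha|$.

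Since $z(\hat x_j)\equiv c\pmod{\pi^m}$, each $\pi\in I$ divides $\mathcal D$ to order at least $m\sigma\mathcal S/2$. For large $e$ we have $Nrm\ge\eta e/2$. Therefore
$$\deg\mathcal D\ge\frac{\eta\sigma}{4}\,e\,\mathcal S\ge\frac{\eta^2\lambda}{16\kappa}\,e\,\mathcal S.$$
This contradicts \eqref{lambda} and \eqref{upper}.
\end{proof}

\subsection{Proof of theorem C}
We want to cut down the dimension repeatedly without paying for a new set of primes each time. The difficulty is that a variety built from a prime may reduce badly at that prime. We avoid it by comparing the varieties built from the various sets $I\setminus\{\pi\}$.

For $i=0,\dots,N$ and each set $I$ of $N+i$ primes, we construct a subset $\Sigma_I\subset\Sigma$ and, for $\hat x\in\Sigma_I$, an irreducible variety $Y(\hat x,I)\ni\hat x$ of bounded degree, such that
\begin{enumerate}
\item[(a)] $Y(\hat x,I)$ is thin or has dimension $\le N-i$;
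\item[(b)] $Y(\hat x,I)$ takes boundedly many values on each $I$-class;
\item[(c)] each $\hat x\in\Sigma$ lies in $\Sigma_I$ for a proportion $1-o(1)$ of the sets $I$, uniformly as $e\to\infty$.
\end{enumerate}
For $i=0$, take $\Sigma_I=\Sigma$ and $Y(\hat x,I)=\mathbb A^N$.

Now let $|I|=N+i+1$. For $\pi\in I$, write $Y_\pi=Y(\hat x,I\setminus\{\pi\})$. We put $\hat x$ in $\Sigma_I$ if the following two conditions hold for every $\pi\in I$:
\begin{itemize}
\item $\hat x\in\Sigma_{I\setminus\{\pi\}}$;
\item if $Y_\pi$ is not thin and $\Delta_{Y_\pi}(\hat x)\ne0$, then $\pi\nmid\Delta_{Y_\pi}(\hat x)$.
\end{itemize}
The polynomial $\Delta_{Y_\pi}(\hat x)$ depends only on $\hat x$ and $I\setminus\{\pi\}$. It has degree $O(e)=O(r)$, so it excludes only boundedly many $\pi$. The number of primes tends to infinity with $e$. Hence (c) persists.

For $\hat x\in\Sigma_I$, define $Y(\hat x,I)$ by the first of the following rules that applies.
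\begin{itemize}
\item If some $Y_\pi$ is thin, take it.
\item If two of the $Y_\pi$ differ, take a component through $\hat x$ of their intersection.
\item If they all equal $Y$ and $\Delta_Y(\hat x)=0$, take a component through $\hat x$ of $Y\cap\{\Delta_Y=0\}$.
\item Otherwise they all equal $Y$, and no $\pi\in I$ divides $\Delta_Y(\hat x)$. Proposition \ref{det} gives a hypersurface through $\hat x$ not containing $Y$. It depends only on $Y$, on $I$ and on the $I$-class. Take a component through $\hat x$ of its intersection with $Y$.
\end{itemize}
Property (a) is clear. Property (b) and the degree bound follow from B\'ezout's theorem.

For $i=N$, all the varieties are thin. By (c), some $I$ satisfies $|\Sigma_I|\ge|\Sigma|/2$. By (b), \eqref{classes} and lemma \ref{thin}, we get $|\Sigma|\ll q^{(4b+1)\eta e}$. So $|\Sigma|\le q^{\eps e}$ for large $e$. \qed

\subsection{Proof of corollary C}
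We may assume that $\F_q$ is the constant field of $M$ and that $g$ is large. Put $h=|\Pic^0(M)|$ and $h_\ell=|\Pic^0(M)[\ell]|$. Write $\mathcal L(\cdot)$ for Riemann--Roch spaces.

Let $A_j$ be the number of effective divisors of degree $j$. Comparing the zeta function of $M$ with the $n$-th power of that of $k$ gives $A_j\le(j+1)^{2n}q^j$. As $A_{2g}\ge hq^g$, we get $h\le(2g+1)^{2n}q^g$.

Put $N=g+\lceil\sqrt g\rceil$. A divisor class of degree $N$ with index of speciality $i\ge1$ contains at most $q^{N-g+1+i}$ effective divisors. Its Serre dual contains at least $q^{i-1}$. So the number of special effective divisors of degree $N$ is at most
$$q^{N-g+2}A_{2g-2-N}\le(2g)^{2n}q^g.$$

Call a place $\ip$ of $M$ of degree $N$ \emph{good} if it is non-special, unramified over $k$, and lies over a monic irreducible polynomial $a_\ip$ of degree $N$. By the Weil bound, there are at least $q^N/2N$ places of degree $N$. The last two conditions discard $O(q^{N/2})$ of them. Hence there are at least $q^N/4N\ge h$ good places.

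The classes of degree $N$ form $h/h_\ell$ cosets of $\Pic^0(M)[\ell]$. So one coset contains at least $h_\ell$ good places. Fix one of them, $\ip_0$, and put $a_0=a_{\ip_0}$. At least $h_\ell-n$ of the others, $\ip$, have $a_\ip\ne a_0$. Each gives a function $f\in\mathcal L(\ell\ip_0)$ with divisor $\ell\ip-\ell\ip_0$. It satisfies $a_0^\ell N_{M/k}(f)=c\,a_\ip^\ell$ for some $c\in\F_q^*$.

Split the direct image of $\mathcal O(\ell\ip_0)$ on $\mathbb P^1$. This gives at most $n$ elements $\omega_i$, linearly independent over $k$, and integers $0\le e_i\le\ell N$, such that $\mathcal L(\ell\ip_0)=\{\sum x_i\omega_i:x_i\in R,\ \deg x_i\le e_i\}$. Consider
$$F_c(X,A)=a_0^\ell\,N_{M/k}\Big(\sum X_i\omega_i\Big)-cA^\ell,\qquad\deg X_i\le e_i,\quad\deg A\le N.$$
By Gauss's lemma at every place of $k$, its coefficients are polynomials of degree $\le e:=\ell N$. Each $\ip$ above gives a zero $(f,a_\ip)$ of some $F_c$, at which $\partial F_c/\partial A\ne0$.

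An element $(f_1,a_1)$ of the space $T_{(f,a_\ip)}$ satisfies
$$\Tr_{M/k}(f_1/f)=\ell a_1/a_\ip,\qquad f_1/f\in\mathcal L(\ell\ip).$$
The completion of $M$ at $\ip$ equals that of $k$ at $a_\ip$, and $f_1/f$ is regular at all other places. So $f_1/f$ has the same polar part there as its trace, which has at most a simple pole. Thus $f_1/f\in\mathcal L(\ip)$. As $f_1$ determines $a_1$, we get
$$\dim T_{(f,a_\ip)}\le\dim\mathcal L(\ip)=N-g+1=o(e).$$
Theorem C gives $h_\ell-n\le(q-1)q^{o(g)}$. \qed

\section{Proof of theorem \ref{cheb} and theorem \ref{emb}}

\subsection{Proof of theorem \ref{cheb}}
There are finitely many places of each degree, so $|S|=o(D)$. By the Riemann--Hurwitz formula, $M$ has genus $O(D)$. The inertia groups of $\Omega/M$ are cyclic. By class field theory, the quotient of $\Gal(\Omega/M)$ by these groups is $\Pic(M)/\ell$, of order $\ell\,|\Pic^0(M)[\ell]|$. So corollary C gives $[\Omega:K]=q^{o(D)}$. As $\Omega/K$ is tame, its genus $g_\Omega$ is also at most $q^{o(D)}$.

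The constant field of $\Omega$ has bounded degree over $\F_q$, because $\Gal(\Omega/K)$ has bounded exponent. Let $\sigma\in\Gal(\Omega/K)$, and let $j$ be such that $\sigma$ acts on the constants as the $q^j$-th power. By the effective Chebotarev theorem \cite[Proposition 6.4.8]{FJ}, at least
$$\frac{q^j-O\big(([\Omega:K]+g_\Omega)\,q^{j/2}\big)}{j\,[\Omega:K]}$$
places of degree $j$ have the class of $\sigma$ as Frobenius class. This exceeds $|S|$ for some admissible $j=o(D)$. \qed

\subsection{Two lemmas}
The plan of the proof of theorem \ref{emb} is that of Shafarevich's theorem, as presented in \cite{SW} and \cite[IX.6]{NSW}. One solves a much larger embedding problem, shrinks it to kill the obstructions, and keeps the new decomposition groups cyclic. Here the shrinking must preserve most of the local data, and the new places must be small.

\subsubsection{Shrinking}
Put $[n]=\{1,\dots,n\}$. Consider functors $F$ from the sets $[n]$, with partially defined maps, to finite $\F_\ell$-vector spaces, such that $F(0)=0$. Let $e_i$ be the identity of $[n]$ made undefined at $i$. The $e_i$ are commuting idempotents. So $F(n)=\bigoplus_{J\subset[n]}F(n)_J$, where $e_i$ acts on $F(n)_J$ as $0$ if $i\in J$ and as $1$ otherwise.

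We say that $F$ has \emph{degree $\le d$} if $F(n)_J=0$ whenever $|J|>d$. This property is preserved by additive functors. It passes from the outer terms of a three-term exact sequence to the middle term. Degrees add under tensor products.

\begin{lemma}\label{shrink}
Let $F$ have degree $\le d$, let $\omega\in F(n)$, and let $f_0:[n]\to[n']$ be a map. Then $f_*\omega=0$ for some restriction $f$ of $f_0$ which is undefined at no more than $(\ell-1)d\dim F(n')$ points.
\end{lemma}

\begin{proof}
This is an argument of Chevalley--Warning type. Let $\lambda\in\{0,1\}^n$ be the indicator of the set where $f$ is undefined. Then
$$f_*\omega=\sum_J\prod_{i\in J}(1-\lambda_i)\ f_{0*}(\omega_J).$$
Its coordinates $c_j(\lambda)$ are polynomials of degree $\le d$. They vanish at $(1,\dots,1)$, since $F(0)=0$. So the multilinear polynomial which agrees with $\prod_j(1-c_j^{\ell-1})$ on $\{0,1\}^n$ is non-zero, of degree $\le(\ell-1)d\dim F(n')$. Take for $\lambda$ the indicator of one of its monomials of least degree. The polynomial is non-zero at $\lambda$, so all $c_j(\lambda)$ vanish.
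\end{proof}

\subsubsection{Three auxiliary places}
The next lemma is a quantitative form of a pigeonhole argument of Shafarevich.

\begin{lemma}\label{three}
Let $M,S$ be as in theorem \ref{cheb}, and let $L\subset M$ be Galois over $K$, with $\mu_\ell\subset L$. Let $t$ be an id\`ele of $L$ supported on places above $S$ which are totally split over $K$ and pairwise non-conjugate. Assume that the Artin symbol of $t$ is killed by every character $\Gal(M/L)\to\F_\ell$.

Then there are $x\in L^*$ and a set $T$ of three places of $K$ outside $S$, of degree $o(D)$ and totally split in $M$, such that
\begin{enumerate}
\item $x/t$ is an $\ell$-th power at every place above $S$;
\item the valuations of $x$ outside $S\cup T$ are divisible by $\ell$;
\item for $v\in T$, the element $x$ is an $\ell$-th power at all places above $v$ but one.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct a sequence, of bounded length, of elements $x_j\in L^*$ and of places $\iq_j$ of $L$. The $\iq_j$ lie over distinct places $v_j\notin S$, of degree $o(D)$ and totally split in $M$. Each $x_j$ satisfies (1). Modulo $\ell$, its valuation is $1$ at $\iq_j$ and $0$ at the other places outside $S$. Moreover, at the places above $v_1,\dots,v_{j-1}$, the class of $x_j$ modulo $\ell$-th powers can be any prescribed class of units.

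To find $x_j$, let $t'$ be the product of $t$ and the prescribed units. Put $S'=S\cup\{v_1,\dots,v_{j-1}\}$. The Artin symbol of $t'$ is trivial on $\Omega(L,S')\cap M$. So its inverse extends from $\Omega(L,S')$ to an element of $\Gal(\Omega(M,S')/M)$. Theorem \ref{cheb} realizes this element as a Frobenius, which gives $v_j$ and $\iq_j$. The product of $t'$ and a uniformizer at $\iq_j$ has trivial Artin symbol in $\Omega(L,S')$. By class field theory it equals some $x_j\in L^*$, up to $\ell$-th powers and units outside $S'$.

Write $\mu_\ell$ additively. Let $\mathcal C$ be the group of functions $\Gal(L/K)\setminus\{1\}\to\mu_\ell$, with the involution $c^*(\sigma)=\sigma c(\sigma^{-1})$. Using the $\ell$-th power residue symbol, define $[i,j]\in\mathcal C$ by
$$[i,j](\sigma)=\Big(\frac{\sigma x_j}{\iq_i}\Big).$$
For $i<j$, we can prescribe $[i,j]$ freely. For $\sigma\ne1$, the id\`eles $t$ and $\sigma t$ have disjoint supports. So only $\iq_i$ and $\sigma\iq_j$ contribute to Hilbert reciprocity for $(x_i,\sigma x_j)$, and we get
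$$[i,j]=[j,i]^*\qquad\text{for all }i,j.$$

We claim that $s_i=[i,i]$ is of the form $c+c^*$. If $\ell$ is odd, take $c=s_i/2$. If $\ell=2$, it suffices to show that $s_i(\sigma)=0$ for each involution $\sigma$. Compare the Hasse invariants of the binary quadratic forms $\Tr(x_iu^2)$ and $\Tr(u^2)$, where $u\in L$ and $\Tr=\Tr_{L/L^\sigma}$.
\begin{itemize}
\item At a non-split place of $L^\sigma$ above $S$, the element $x_i$ is a square, so the forms are isometric.
\item At any other non-split place, both forms are isometric to unimodular ones, so both invariants are trivial.
\item At a split place, the invariants differ by the Hilbert symbol $(x_i,\sigma x_i)$. This symbol is trivial except possibly below $\iq_i$, where it equals $s_i(\sigma)$.
\end{itemize}
The product formula proves the claim. For each value $s$ that occurs, fix $c(s)$ with $s=c(s)+c(s)^*$.

When constructing $x_j$, we prescribe $[i,j]$ for each $i<j$ as follows. We take $[i,j]=c(s_i)$ if no index strictly between $i$ and $j$ has value $s_i$, and $[i,j]=-c(s_i)^*$ otherwise. After $2|\mathcal C|+1$ steps, some value $s$ has occurred three times. Let $i<j<k$ be its first three occurrences, and put $c=c(s)$. Then $[i,j]=[j,k]=c$ and $[i,k]=-c^*$.

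Put $x=x_ix_j^{-1}x_k$ and $T=\{v_i,v_j,v_k\}$. The symbols of the conjugates $\sigma x$, for $\sigma\ne1$, at $\iq_i$, $\iq_j$ and $\iq_k$ are given respectively by
$$s-c-c^*,\qquad c^*-s+c,\qquad-c-c^*+s.$$
All three vanish, which proves (3). Properties (1) and (2) are clear.
\end{proof}

\subsection{Proof of theorem \ref{emb}}
For a finite Galois module $A$ killed by $\ell$, put $A^*=\Hom(A,\mu_\ell)$. Let $\Sha^i$ denote the group of everywhere locally trivial classes. We use Poitou--Tate duality \cite[VIII.6]{NSW} in two forms:
\begin{itemize}
\item $\Sha^2(K,A)$ is dual to $\Sha^1(K,A^*)$;
\item the images of $H^1(K,A)$ and $H^1(K,A^*)$ in the restricted products of the local groups are exact annihilators of each other.
\end{itemize}

\subsubsection{The larger problems}
For a group $\Pi$, put $\Pi^{(1)}=\Pi$ and $\Pi^{(\nu+1)}=(\Pi^{(\nu)})^\ell[\Pi^{(\nu)},\Pi]$. Choose $c\ge1$ with $P^{(c+1)}=1$. Let $P^{*n}$ be the free product of $n$ copies of $P$, with the diagonal action of $U$. Set
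$$\Pi_\nu(n)=P^{*n}/(P^{*n})^{(\nu+1)},\qquad A_\nu(n)=\ker\big(\Pi_\nu(n)\to\Pi_{\nu-1}(n)\big).$$
The group $\Pi_\nu(n)$ is a finite $\ell$-group of exponent dividing $\ell^\nu$. Its subgroup $A_\nu(n)$ is central and elementary abelian. We have $\Pi_0(n)=1$ and $\Pi_c(1)=P$.

A partial map $f$ acts by sending the $i$-th copy of $P$ to the $f(i)$-th copy, or to $1$ if $f(i)$ is undefined. The space $A_\nu(n)$ is spanned by iterated commutators and $\ell$-th powers which involve at most $\nu$ copies. So the functor $A_\nu$ has degree $\le\nu$.

Let $L$ be the field cut out by $\varphi$, with $\mu_{\ell^c}$ adjoined, and put $\Delta=\Gal(L/K)$. For each $i\ge1$ and each $h\in P$, add to $S_i$ a new place $v$ of degree $o(D)$ which is totally split in $L$. Equip it with the unramified $\rho_v$ that sends Frobenius to $h$.

A \emph{solution of level $\nu$} consists of a surjective partial map $\beta$ from $[n]$ to some $[n']$, a lift $\rho:\Gamma_K\to\Pi_\nu(n')\rtimes U$ of $\varphi$, and a set $T$ of places outside $S$, such that
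\begin{enumerate}
\item[(a)] if $v\in S_i$ and $\beta(i)$ is defined, then $\rho|_{\Gamma_v}$ is $\Pi_\nu(n')$-conjugate to $\rho_v$, placed in the $\beta(i)$-th copy; for the other $v\in S$, it is $\Pi_\nu(n')$-conjugate to $\varphi|_{\Gamma_v}$;
\item[(b)] $\rho$ is unramified outside $S\cup T$, and $\deg T=o(D)$;
\item[(c)] each $v\in T$ is totally split in $L$, and $\rho(\Gamma_v)$ is cyclic.
\end{enumerate}
The added places force $\rho(\Gamma_L)=\Pi_\nu(n')$, because any conjugates of a set of generators of an $\ell$-group still generate it. The map $\varphi$ is a solution of level $0$, with $\beta$ the identity. Composing a solution with a surjective partial map gives a solution; we call this \emph{shrinking}.

We shall raise the level by one using three shrinkings. Each kills one element of a functor $F$ of degree $\le2c$. In each case $\dim F(n')\le h(n')$, for a function $h$ depending only on $P$ and $U$.

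Granting this, choose integers $n_{3c}=1,n_{3c-1},\dots,n_0=n$ in this order, with
$$n_j\ge(B_j+1)n_{j+1},\qquad n_j\ge3c\,2^jB_j/\eps,\qquad\text{where }B_j=2c(\ell-1)h(n_{j+1}).$$
For the $j$-th shrinking, apply lemma \ref{shrink} to a map $[n_j]\to[n_{j+1}]$ whose fibres have sizes differing by at most one. The restricted map is still surjective. Before this step, the fibres of $\beta$ have at most $2^jn/n_j$ elements. So the step removes at most $\eps n/3c$ indices from the domain of $\beta$. The final solution has level $c$ and $n'=1$. It proves the theorem, with $I$ the domain of $\beta$.

\subsubsection{First shrinking: a global lift}
Let $\rho$ be a solution of level $\nu-1$, and write $A=A_\nu(n')$. After each shrinking, we keep the same letters for the images of all objects.

Every $\rho|_{\Gamma_v}$ has a lift $\tilde\rho_v$ to $\Pi_\nu(n')\rtimes U$, which we choose as follows. For $v\in S$, it is a conjugate of the homomorphism prescribed in (a). For $v\in T$, it has cyclic image; this is possible because $\Gamma_v^{\rm ab}/\ell^c\simeq(\Z/\ell^c)^2$. Elsewhere it is unramified.

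The obstruction to lifting $\rho$ therefore lies in $\Sha^2(K,A)$. This is a functor of degree $\le\nu$, and the obstruction is compatible with shrinking. The dual group $\Sha^1(K,A^*)$ is contained in $H^1(\Delta,A^*)$ by the Chebotarev theorem, which gives the dimension bound. After shrinking, $\rho$ has a lift $\rho'$.

\subsubsection{Second shrinking: the local conditions}
The lifts $\tilde\rho_v$ and $\rho'|_{\Gamma_v}$ differ by a cocycle: $\tilde\rho_v=c_v\cdot\rho'|_{\Gamma_v}$. Its class in $H^1(K_v,A)$ is unramified for almost all $v$. The local Tate pairings define a linear form
$$\theta(x)=\sum_v\langle c_v,x_v\rangle\qquad\text{on }H^1(K,A^*).$$

Let $M$ be the compositum of $L$ and the field cut out by $\rho$. Then $\Gal(M/K)=\Pi_{\nu-1}(n')\rtimes\Delta$. Let $A'$ be the $\F_\ell$-dual of $A^*$. The restriction of $\theta$ to $H^1(\Gal(M/K),A^*)$ is an element of
$$F(n')=H_1\big(\Pi_{\nu-1}(n')\rtimes\Delta,\ A'\big),$$
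compatible with shrinking. The Hochschild--Serre exact sequence
$$\big(\Pi_{\nu-1}(n')^{\rm ab}\otimes A'\big)_\Delta\to F(n')\to H_1(\Delta,A')$$
shows that $F$ has degree $\le\nu+1$, and it bounds the dimension. After shrinking, $\theta$ vanishes on $H^1(\Gal(M/K),A^*)$.

Put $S'=S\cup T$ and $\Omega=\Omega(M,S')$. Let $H\subset H^1(K,A^*)$ be the group of classes unramified outside $S'$. Then $\theta|_H$ factors through the restriction map $H\to\Hom(\Gal(\Omega/M),A^*)$. So there are elements $\sigma_j\in\Gal(\Omega/M)$ and linear forms $\lambda_j$ on $A^*$, for $1\le j\le\dim A$, such that
$$\theta(x)=\sum_j\lambda_j(x(\sigma_j))\qquad(x\in H).$$
By theorem \ref{cheb}, the $\sigma_j$ are Frobenius elements above a set $Q$ of places outside $S'$, with $\deg Q=o(D)$. These places are totally split in $M$. The form $\theta$ kills every $x\in H$ which is locally trivial on $Q$.

By Poitou--Tate duality, there is then a class $z\in H^1(K,A)$ such that $z_v=c_v$ for $v\in S'$, and $z_v-c_v$ is unramified for $v\notin S'\cup Q$. Replace $\rho'$ by $z\cdot\rho'$. Now $\rho'$ is $A$-conjugate to $\tilde\rho_v$ at each $v\in S'$, and it is unramified outside $S'\cup Q$. For $v\in Q$, the restriction $\rho'|_{\Gamma_v}$ is a homomorphism to $A$, whose image may fail to be cyclic.

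\subsubsection{Third shrinking: cyclic decomposition groups}
Identify $\mu_\ell$ with $\F_\ell$ over $L$. For $v\in Q$, let $w(v)$ be the place of $L$ defined by $\Gamma_v$. The element
$$\Theta=\sum_{v\in Q}{\rm inv}_{w(v)}\big(\rho'|_{\Gamma_v}\cup\rho'|_{\Gamma_v}\big)\in A\otimes A$$
is compatible with shrinking, and $A_\nu\otimes A_\nu$ has degree $\le2\nu$. After shrinking, $\Theta=0$.

Choose a basis $a_1,\dots,a_k$ of $A$, and write $\rho'|_{\Gamma_v}=\sum_j\chi_{j,v}\,a_j$ for $v\in Q$. Let $t_j$ be an id\`ele of $L$, supported on the places $w(v)$, whose Kummer character at $w(v)$ is $\chi_{j,v}$. The equality $\Theta=0$ means that
\begin{equation}\label{orth}
\sum_{v\in Q}{\rm inv}_{w(v)}(\chi_{i,v}\cup\chi_{j,v})=0\qquad\text{for all }i,j.
\end{equation}

We apply lemma \ref{three} to $t_1,\dots,t_k$ in turn, to obtain elements $x_j$ and sets $T_j$. At step $j$, the set of places is $S'\cup Q\cup T_1\cup\dots\cup T_{j-1}$. The field is the compositum $M_j$ of $L$, the field cut out by $\rho'$, and the fields $L((\sigma x_i)^{1/\ell})$ for $i<j$ and $\sigma\in\Delta$.

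Let us check the hypothesis on $t_j$. Through $\rho'$ and the Kummer characters, $\Gal(M_j/L)$ embeds in $\Pi_\nu(n')\times V$, with $V$ an $\F_\ell$-vector space. The groups $\Gamma_v$, for $v\in Q$, map into $A\times V$. On the intersection of $\Gal(M_j/L)$ with $A\times V$, any character $\chi:\Gal(M_j/L)\to\F_\ell$ is a linear combination of the coordinates. At $w(v)$, the Kummer character of $\sigma x_i$ is $\chi_{i,v}$ if $\sigma=1$, and is trivial otherwise. So $\chi|_{\Gamma_v}=\sum_i\gamma_i\chi_{i,v}$, with coefficients $\gamma_i$ independent of $v\in Q$. By \eqref{orth}, $\chi$ kills the Artin symbol of $t_j$.

View $x_j$ as a class in $H^1(L,\F_\ell)$, and put $z_j={\rm cor}_{L/K}(x_j\,a_j)\in H^1(K,A)$. The localization of $z_j$ at $v$ is the sum of the local corestrictions from the places above $v$. Therefore:
\begin{itemize}
\item it is $\chi_{j,v}\,a_j$ at $v\in Q$;
\item it is zero on $S'$ and on $T_i$ for $i<j$, by lemma \ref{three}(1);
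\item it is zero on $T_i$ for $i>j$, because these places are totally split in $M_i$;
\item it has cyclic image on $T_j$, by lemma \ref{three}(3);
\item it is unramified elsewhere.
\end{itemize}

Put $\rho''=(-\sum_jz_j)\cdot\rho'$. It is $A$-conjugate to $\rho'$ at each place of $S'$, and trivial at each place of $Q$. It has cyclic image at the places of each $T_j$, since $\rho'$ is trivial there. It is unramified elsewhere. So $\rho''$, with the set $T\cup T_1\cup\dots\cup T_k$, is a solution of level $\nu$. This completes the induction. \qed

\begin{thebibliography}{BCPZZ}
\bibitem[Alb]{Alb} B. Alberts, \emph{The weak form of Malle's conjecture and solvable groups}, arXiv:1804.11318.
\bibitem[BSW]{BSW} M. Bhargava, A. Shankar, X. Wang, \emph{Geometry-of-numbers methods over global fields I}, arXiv:1512.03035.
\bibitem[BP]{BP} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
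\bibitem[BCPZZ]{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.
\bibitem[DW]{DW} B. Datskovsky, D. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988).
\bibitem[D\`eb]{Deb} P. D\`ebes, \emph{On the Malle conjecture and the self-twisted cover}, Israel J. Math. 218 (2017).
\bibitem[DG]{DG} P. D\`ebes, N. Ghazi, \emph{Galois covers and the Hilbert--Grunwald property}, Ann. Inst. Fourier 62 (2012).
\bibitem[Dema]{Demailly} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).
\bibitem[Deme]{Demeio} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.
\bibitem[ETW]{ETW} J. Ellenberg, T. Tran, C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
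\bibitem[EV]{EV} J. Ellenberg, A. Venkatesh, \emph{Counting extensions of function fields with bounded discriminant and specified Galois group}, Progr. Math. 235, Birkh\"auser, 2005.
\bibitem[FJ]{FJ} M. Fried, M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.
\bibitem[GG]{GG} M. Green, P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem[KM]{KM} J. Kl\"uners, G. Malle, \emph{Counting nilpotent Galois extensions}, J. Reine Angew. Math. 572 (2004).
\bibitem[LL]{LL} A. Landesman, I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[Mal]{Mal} G. Malle, \emph{On the distribution of Galois groups}, J. Number Theory 92 (2002).
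\bibitem[Mot]{Mot} F. Motte, \emph{On the Malle conjecture and the Grunwald problem}, arXiv preprint, 2018.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[Sal]{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).
\bibitem[San]{San} T. Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.
\bibitem[SW]{SW} A. Schmidt, K. Wingberg, \emph{\v Safarevi\v c's theorem on solvable groups as Galois groups}, arXiv:math/9809211.
\bibitem[Wri]{Wri} D. Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. 58 (1989).
\end{thebibliography}

\end{document}
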